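\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bdy}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
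\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\TV}{TV}

\begin{document}

\title{A categorification of the 3D index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 3D index of Dimofte, Gaiotto and Gukov is a family of $q$-series computed from the Neumann--Zagier matrix of an ideal triangulation. We show that it is the graded Euler characteristic of a homology theory built from the embedded surfaces in the 3-manifold, with no reference to a triangulation. This holds for every cusped hyperbolic 3-manifold and every peripheral charge. We also prove that the index is Weyl symmetric at each cusp, and that closed essential surfaces are linearly independent in the homology.
\end{abstract}

\maketitle

\section{Introduction}

Neumann and Zagier found a symplectic structure in the gluing and cusp equations of an ideal triangulation~\cite{NZ}. Mathews and Purcell traced this structure to curves on the Heegaard surface that surrounds the edges~\cite{MP}. One of its main uses is the \emph{3D index} of Dimofte, Gaiotto and Gukov~\cite{DGG}. The index takes the coefficients of the equations as input, and returns a Laurent series in $q^{1/2}$ for each peripheral homology class.

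A good deal is known about these series. Garoufalidis, Hodgson, Rubinstein and Segerman proved that they converge exactly when the triangulation is \emph{1-efficient}, meaning that its only connected embedded closed normal surfaces with $\chi\geq 0$ are the vertex links. They obtained an invariant of hyperbolic manifolds by using the Epstein--Penner decomposition~\cite{GHRS}. Garoufalidis, Hodgson, Hoffman and Rubinstein rewrote the index as a sum over singular normal surfaces~\cite{GHHR}. Garoufalidis and van der Veen~\cite{GV} identified it with a limit of Turaev--Viro sums due to Frohman and Kania-Bartoszynska~\cite{FKB}. There are also a meromorphic extension~\cite{GK}, a Dehn filling formula~\cite{CHR}, and a proposed refinement~\cite{GJKL}.

All of this work starts from a triangulation. The coefficients of the index are integers, and physics presents them as Euler characteristics of spaces of states attached to the manifold. One would like to have such spaces, defined from the topology of the manifold alone, and so to know what the integers count.

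Here we construct them. Throughout, $M$ is a compact connected oriented 3-manifold whose boundary consists of tori $T_1,\dots,T_r$, with $r\geq1$. Let $c\subset\bdy M$ be a disjoint union of essential simple closed curves, possibly empty, and let $\xi\in H_2(M,\bdy M;\ZZ/2)$ satisfy $\bdy\xi=[c]$. In Section~\ref{Sec:Complex} we define vector spaces $\HH^\xi_{h,d}(M,c)$ from families of embedded surfaces with boundary $c$. A single surface $S$ gives a class with $h=0$ and $d=-\chi(S)$. We write $I^\xi_\TT(\vec c\,)$ for the 3D index of a triangulation $\TT$ at an oriented multicurve $\vec c$; the definition is recalled in Section~\ref{Sec:Euler}.

\begin{named}{Theorem~\ref{Thm:Main}}
Let $\TT$ be a 1-efficient ideal triangulation of $M$. Then $\bigoplus_h\HH^\xi_{h,d}(M,c)$ is finite dimensional for each $d$, it vanishes for $d\ll0$, and
\[
\sum_{h,d}(-1)^h(-q^{1/2})^d\dim\HH^\xi_{h,d}(M,c)=\sum_{\vec c}I^\xi_\TT(\vec c\,),
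\]
where $\vec c$ runs over the orientations of $c$.
\end{named}

Every cusped hyperbolic 3-manifold has a 1-efficient triangulation~\cite{GHRS}, so the theorem applies to all of them. When $c$ is empty the right side is the index at charge zero. In general the terms on the right can be separated, because of the following symmetry.

\begin{named}{Theorem~\ref{Thm:Weyl}}
Let $\TT$ be 1-efficient. Then $I^\xi_\TT(\vec c\,)$ is unchanged when the orientation of $\vec c$ is reversed on any one boundary torus.
\end{named}

For example, suppose $r=1$ and $\gamma$ is a simple closed curve. One copy of $\gamma$ gives Euler characteristic $2I^\xi_\TT(\gamma)$, two parallel copies give $2I^\xi_\TT(2\gamma)+2I^\xi_\TT(0)$, and so on. By induction on the number of curves, the homology determines every value of the index.

\subsection{Surfaces with blobs}
Our starting point is the skein module of surfaces defined by Bar-Natan's relations~\cite{BN,AF}. We replace it by a chain complex, which is a version of the blob complex of Morrison and Walker~\cite{MW}. The idea that Bar-Natan's relations should give a categorified Turaev--Viro theory in this way is not ours. Hogancamp, Rose and Wedrich constructed the layer of such a theory that belongs to surfaces with boundary~\cite{HRW}.

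The new work lies in controlling this complex on a manifold with cusps. A triangulation filters it by intersection numbers with the edges. The graded pieces are assembled from the categorified Jones--Wenzl projectors of Cooper and Krushkal~\cite{CK}, and we prove two estimates for them. The first is a quadratic lower bound on degrees in a tetrahedron containing two types of quadrilateral. With 1-efficiency, it leaves finitely many pieces in each degree, up to adding boundary tori. The second says that adding a boundary torus is eventually a quasi-isomorphism; it is in the spirit of Rozansky's tails in Khovanov homology~\cite{Roz}. We then remove the boundary tori with a mapping cone.

\subsection{Applications}
The homology does not involve $\TT$, so Theorems~\ref{Thm:Main} and~\ref{Thm:Weyl} explain, without Pachner moves, why all 1-efficient triangulations give the same index. The homology also retains surfaces that may cancel in the index.

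\begin{named}{Theorem~\ref{Thm:Essential}}
Let $M$ be irreducible with incompressible boundary. The isotopy classes of closed essential surfaces with Euler characteristic $-d$ are linearly independent in $\bigoplus_\xi\HH^\xi_{0,d}(M,\emptyset)$.
\end{named}

Thus a single theory has the 3D index as its Euler characteristic, and bounds in its lowest homological degree the count of essential surfaces studied in~\cite{DGR}. The underlying complex also makes sense for closed manifolds, but we prove no finiteness statement in that case.

\subsection{Organisation}
Section~\ref{Sec:Complex} defines the homology and proves a gluing formula. Section~\ref{Sec:Planar} contains the estimates for projectors. In Section~\ref{Sec:Filtration} we describe the filtration given by a triangulation, and in Section~\ref{Sec:Finite} we deduce finiteness. Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Euler} and Theorem~\ref{Thm:Weyl} in Section~\ref{Sec:Weyl}. Section~\ref{Sec:Examples} treats essential surfaces and two examples.

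\section{A chain complex of surfaces}\label{Sec:Complex}

We work over the field $\Bbbk$ obtained from $\QQ$ by adjoining countably many indeterminates. These enter only in Definition~\ref{Def:Homology}; everything else is defined over $\QQ$.

Complexes have a homological degree and a second grading, preserved by the differential, which we simply call \emph{degree}. Put $v=-q^{1/2}$, and write $v^sC$ for $C$ with its degree raised by $s$. The \emph{order} $\ord C$ is the infimum of the degrees in which $C$ has homology. The order of a chain map is the order of its cone. We say $C$ has \emph{finite type} if $\ord C>-\infty$ and its total homology in each degree is finite dimensional. It then has a graded Euler characteristic $\chi_v(C)\in\ZZ((v))$.

Manifolds are smooth, may have corners, and have collared boundary. Submanifolds are products near the boundary. In a singular simplex of submanifolds we require this on a collar of uniform width.

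\subsection{Configurations}
Let $A=\Bbbk[\delta]/(\delta^2)$ be Khovanov's Frobenius algebra~\cite{Kh}, with $1$ in degree $-1$, with $\delta$ in degree $1$, and with counit $1\mapsto0$, $\delta\mapsto1$. For a closed 1-manifold $\gamma$, let $A(\gamma)$ be the tensor product of one copy of $A$ for each component. An orientable cobordism $S$ from $\gamma$ to $\gamma'$ induces a map $A(\gamma)\to A(\gamma')$ of degree $-\chi(S)$, compatibly with gluing.

\begin{definition}
Let $N$ be a compact 3-manifold and $\gamma\subset\bdy N$ a closed 1-manifold. A \emph{configuration} is a pair $(U,S)$ as follows.
\begin{enumerate}
\item $U$ is a finite set of disjoint parametrised closed balls in the interior of $N$, called \emph{blobs}.
\item $S$ is a compact surface, properly embedded in the complement of the open blobs, with $S\cap\bdy N=\gamma$.
\end{enumerate}
Its \emph{coefficient space} is $v^{-\chi(S)}A(S\cap\bdy U)$. We write $(U,S)\leq(U',S')$ if each blob of $U$ either is a blob of $U'$ or lies in the interior of one, $S$ is transverse to $\bdy U'$, and $S'$ is the part of $S$ outside $U'$.
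\end{definition}

The part of $S$ inside $U'$ lies in a union of balls, so it is orientable. It therefore induces a degree preserving map of coefficient spaces.

Let $\cN_p$ be the space of chains $(U_0,S_0)\leq\dots\leq(U_p,S_p)$. It has the $C^\infty$ topology, and chains with different patterns of equal and nested blobs lie in different components. The coefficient space of $(U_0,S_0)$ is a local system on $\cN_p$. The singular $p$-chains of $\cN_p$ with these coefficients form a simplicial vector space as $p$ varies. We define $C(N,\gamma)$ to be its chain complex. By the Eilenberg--Zilber theorem, we may equally use the double complex of all singular chains on all the $\cN_p$.

Filling the blobs with discs gives a class in $H_2(N,\bdy N;\ZZ/2)$, and $C(N,\gamma)$ splits as a direct sum over these classes. The shuffle map gives a quasi-isomorphism $C(N,\gamma)\otimes C(N',\gamma')\to C(N\sqcup N',\gamma\sqcup\gamma')$. Following it by gluing along parts of the boundary gives strictly associative products.

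\begin{lemma}\label{Lem:Ball}
If $N$ is a ball, evaluating surfaces gives a quasi-isomorphism $C(N,\gamma)\to A(\gamma)$.
\end{lemma}

\begin{proof}
Let $C^\epsilon$ be the subcomplex of configurations that are products on the $\epsilon$-collar. The configuration whose only blob is the complement of the $\epsilon/2$-collar is an upper bound for all of these. Hence the inclusion of $C^\epsilon$ is homotopic to evaluation followed by a section of evaluation. The $C^\epsilon$ exhaust $C(N,\gamma)$.
\end{proof}

\subsection{Gluing}
Let $Y$ be a compact surface with a finite set of marked boundary points. The category $\cC=\cC(Y)$ has as objects the properly embedded compact 1-manifolds with these endpoints. The complex $\cC(x,y)$ is $v^{\chi(x)}$ times the complex of $Y\times[0,\ell]$ with $x$ and $y$ at its two ends. Here the length $\ell>0$ varies continuously as part of the configuration, which does not affect homology. Composition is concatenation. It is associative, and cylinders are units in homology.

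Suppose $N=N_1\cup_YN_2$, with $\gamma$ meeting $\bdy Y$ in the marked points. Let $X(x)$ be the complex of $N_1$ with $x$ on $Y$, and let $Z(x)$ be $v^{\chi(x)}$ times that of $N_2$. In both we include a collar of $Y$ of variable length, so that $\cC$ acts. For a set $\cD$ of objects, let
\[
X\otimes_\cD Z=\bigoplus_{k\geq0}\ \bigoplus_{x_0,\dots,x_k\in\cD}X(x_0)\otimes\cC(x_0,x_1)\otimes\dots\otimes\cC(x_{k-1},x_k)\otimes Z(x_k)[k]
\]
be the bar complex. All tensor products over categories and algebras are meant in this sense. We use two standard facts.
\begin{enumerate}
\item[(B1)] If $x\in\cD$, then $X\otimes_\cD\cC(-,x)\to X(x)$ is a quasi-isomorphism.
\item[(B2)] Adding to $\cD$ objects that are, in the homology category, sums of shifts of objects of $\cD$ does not change the homology of $X\otimes_\cD Z$.
\end{enumerate}
In the homology category isotopic objects are isomorphic. By Lemma~\ref{Lem:Ball}, an object $x$ with an extra contractible circle is isomorphic to $v^{-1}x\oplus vx$.

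The next result corresponds to the gluing theorem of~\cite{MW}. We prove it for our model by cutting at regular levels, as in~\cite{GRW}.

\begin{prop}\label{Prop:Glue}
Gluing gives a quasi-isomorphism from $X\otimes_{\cC}Z$ to the complex of $(N,\gamma)$.
\end{prop}

\begin{proof}
Write $N=N_1\cup Y\times[0,1]\cup N_2$. For $t\in(0,1)$ and an object $x$, let $C_{t,x}\subset C(N,\gamma)$ be spanned by the simplices throughout which some fixed slab about $Y\times\{t\}$ misses the blobs and meets the surface in the product with $x$.

We first show that $\sum C_{t,x}\to C(N,\gamma)$ is a quasi-isomorphism. It suffices to treat the singular chains of one $\cN_p$. A relative cycle is carried by a map from a finite complex $K$ to $\cN_p$, with a subcomplex $L$ each of whose simplices lies in some $C_{t,x}$. Shrink the blobs of $U_p$ radially, by ambient isotopies supported near those blobs and applied to the whole chain. This does not disturb the levels used on $L$. Once the blobs are small, Sard's theorem gives, at each point of $K$, an open set of levels that miss the blobs and are transverse to $S_0$.

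Cover $K$ by finitely many small open sets $K_j$, each with such a level $t_j$ at which $S_0$ is close to a fixed object $x_j$. Choose the $t_j$ distinct from each other and from the levels used on $L$. Deform $S_0$ inside disjoint thin slabs, with cut-off functions on the $K_j$, to be the product with $x_j$ near $t_j$ over a slightly smaller cover. After subdivision the cycle lies in $\sum C_{t,x}$, and $L$ has stayed there throughout. This proves the claim.

The sum is resolved by the \v Cech complex of intersections $C_{t_0,x_0}\cap\dots\cap C_{t_k,x_k}$ with $t_0<\dots<t_k$. Each intersection is the complex of the disjoint union of the pieces cut out by these levels. So the \v Cech complex is quasi-isomorphic to a bar complex whose terms carry the extra labels $t_0<\dots<t_k$.

It remains to forget the labels. Filter by $k$ and take homology. The map becomes $\bigoplus_{t_0<\dots<t_k}V_k\to V_k$, where $V_\bullet$ is the simplicial bar construction of the homology category. This is a quasi-isomorphism for any simplicial vector space; compare~\cite{Seg}. Indeed, both sides are exact in $V$, so it is enough to take the chains on an $n$-simplex. The left side is then the order complex of $\{0,\dots,n\}\times(0,1)$, with $(i,t)<(i',t')$ when $i\leq i'$ and $t<t'$. This poset is directed, hence contractible.
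\end{proof}

\subsection{Removing the boundary tori}
Return to $(M,c)$ and put $c_i=c\cap T_i$. For a co-orientation $\epsilon$ of $c_i$, let $F_\epsilon\subset T_i\times[0,1]$ be obtained from
\[
(c_i\times[0,1])\cup(T_i\times\{\tfrac12\})
\]
by cut and paste along the double circles, so that each annulus rising from $c_i\times\{0\}$ turns to the negative side. Then $\chi(F_\epsilon)=0$ and $\bdy F_\epsilon=c_i\times\{0,1\}$. When $c_i$ is empty there is one such surface, a boundary parallel torus.

For $B\subset\{1,\dots,r\}$, let $M_B$ be $M$ with a collar attached to each $T_i$, $i\in B$. For $i\notin B$, gluing on $F_\epsilon$ gives a degree preserving chain map $\tau_{i,\epsilon}\colon C(M_B,c)\to C(M_{B\cup i},c)$.

\begin{definition}\label{Def:Homology}
Put $\tau_i=\sum_\epsilon\lambda_{i,\epsilon}\tau_{i,\epsilon}$, where the $\lambda_{i,\epsilon}$ are distinct indeterminates. The maps $\tau_i$ make the complexes $C(M_B,c)$ into a commuting cube. Let $K^\xi(M,c)$ be the summand of class $\xi$ in its total complex, with $C(M_B,c)$ raised by $r-|B|$ in homological degree. Define $\HH^\xi_{h,d}(M,c)$ to be the homology of $K^\xi(M,c)$ in homological degree $h$ and degree $d$.
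\end{definition}

For one cusp and $c=\emptyset$, this is the cone of the map that adds a boundary parallel torus. Any two choices of collars and of the surfaces $F_\epsilon$ differ by a diffeomorphism, so up to isomorphism the homology depends only on $(M,c,\xi)$.

\section{Projectors and planar networks}\label{Sec:Planar}

A \emph{box} is a rectangle with $n$ marked points on its top and $n$ on its bottom. By Lemma~\ref{Lem:Ball}, the homology category of a box is Bar-Natan's category of crossingless tangles. Let $e_1,\dots,e_{n-1}$ be the Temperley--Lieb generators. Cooper and Krushkal~\cite{CK} construct complexes $P_n$ over this category with the following properties. We use the conventions of~\cite{Hog}, in which differentials point towards the identity tangle.
\begin{enumerate}
\item[(P1)] $P_0$ and $P_1$ are identity tangles. For $n\geq2$ put $E_j=(P_{n-1}\sqcup1)e_{n-1}\cdots e_{n-j}$. Then $P_n$ is a one-sided twisted complex on the sequence
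\[
E_0\leftarrow vE_1\leftarrow\dots\leftarrow v^{n-1}E_{n-1}\leftarrow v^{n+1}E_{n-1}\leftarrow\dots\leftarrow v^{2n-1}E_1\leftarrow v^{2n+1}E_1\leftarrow\cdots,
\]
which after $E_0$ is periodic up to the shift $v^{2n}$. The first arrow is a saddle.
\item[(P2)] Capping two adjacent strands of $P_n$, at either end, gives a contractible complex.
\item[(P3)] Property (P2), and the fact that the cone of $1\to P_n$ is built from non-identity tangles, characterise $P_n$ up to homotopy equivalence. Its graded Euler characteristic is the Jones--Wenzl projector with loop value $v+v^{-1}$.
\end{enumerate}
By (P3), $P_nP_n\simeq P_n$, and $P_n$ is equivalent to its reflections. We fix maps $P_n\sqcup1\to P_{n+1}$ and $1\sqcup P_n\to P_{n+1}$ extending the identity tangle; they are unique up to homotopy. By (P1) and induction, each term of $P_n$ has the form $v^s\omega$, where $\omega$ is a word in the $e_i$ of length at most $s$. For fixed $n$ the lengths are bounded, and finitely many terms have a given $s$.

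A \emph{network} $D$ is a closed 1-manifold on the sphere passing through some boxes. Let $\br D$ be the complex obtained by putting a projector in each box and applying $A(-)$. Let $|D|$ be the number of circles when each box holds the identity. By (P3), $\chi_v\br D$ is the evaluation of the corresponding spin network.

\begin{lemma}\label{Lem:Naive}
The complex $\br D$ has finite type, and $\ord\br D\geq-|D|$. If the strands of each box lie on distinct circles, then its homology in degree $-|D|$ is one dimensional and lies in homological degree $0$.
\end{lemma}

\begin{proof}
Inserting one letter $e_i$ changes the number of circles by one, and is paid for by a shift of at least one. In the second case the first letter inserted merges two circles, so all terms but the identity have order at least $2-|D|$.
\end{proof}

Three non-negative integers are \emph{admissible} if they have even sum and satisfy the triangle inequalities. Colour the edges of a trivalent graph on the sphere so that they are admissible at each vertex. Replace each edge by that many strands, passing through one or more boxes, and join the strands at the vertices without turning back. This gives a network.

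For the tetrahedral graph, let $\sigma_1\leq\sigma_2\leq\sigma_3$ be the sums of the colours on pairs of opposite edges, and put
\[
a=(\sigma_3-\sigma_2)/2,\qquad b=(\sigma_3-\sigma_1)/2.
\]
The colours are the edge weights of $p_1,\dots,p_4\geq0$ normal triangles in the dual tetrahedron, together with $a$ quadrilaterals of one type and $b$ of another. With $p=\sum p_i$, we have
\begin{equation}\label{Eqn:Circles}
|D|=p+\gcd(a,b)\leq p+a+b=(\sigma_1+\sigma_2)/2.
\end{equation}

\begin{lemma}\label{Lem:Quadratic}
A tetrahedral network satisfies $\ord\br D\geq a^2-(\sigma_1+\sigma_2)/2$.
\end{lemma}

\begin{proof}
We may assume there is one box on each edge. Let $e$ and $e'$ be the two edges that meet both types of quadrilateral, and draw $e$ vertically. Its strands enter two further boxes at the top, in bundles of $p_1+b$ and $p_2+a$. They enter two more at the bottom, in bundles of $p_1+a$ and $p_2+b$. Call these the four side boxes.

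Filter $\br D$ by the terms $v^s\omega$ of the projector on $e$. By (P2), a term is contractible unless the arcs of $\omega$ consist of $k$ nested caps between the two top bundles, $k$ nested cups between the two bottom bundles, and through strands. Suppose $k<a$. Then the vertical line between the left and right side boxes is crossed by $p_3+p_4+2k+b-a$ strands. This is fewer than the $p_3+p_4+a+b$ strands of $e'$, so the term is contractible by (P2) at $e'$. Hence we may assume $k\geq a$.

Let $\omega$ contain $l$ closed loops. Count its crossings with the vertical lines between adjacent strands of the box. Each letter contributes two. The caps and cups need $2k^2$ and each loop needs two, so $s\geq k^2+l$. Now put the identity in the other five boxes. Every circle apart from those $l$ loops passes through the side boxes at least twice, and these have $2(p+a+b)$ strands in all. By Lemma~\ref{Lem:Naive}, the term has order at least $s-l-(p+a+b)\geq a^2-(p+a+b)$.
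\end{proof}

\begin{lemma}\label{Lem:Absorb}
Consider a box of $D$ with $n\geq m$ strands.
\begin{enumerate}
\item Suppose another strand runs alongside the box. Suppose that it and the $m$ nearest strands of the box lie on distinct circles, and run side by side from one end of the box into another box. Let $D'$ be obtained by enlarging the box to contain the strand. Then $\br D\to\br{D'}$ has order at least $2m-|D'|$.
\item Let $D'$ be obtained by creating a small circle alongside the box, labelled $1\in A$, and enlarging the box to contain one arc of it. Then $v^{-1}\br D\to\br{D'}$ has order at least $2m-|D'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use (P1) for $P_{n+1}$, reflected if necessary. In the first case the cone is built from terms $v^sE_j$ with $s\geq j\geq1$. If $j\leq m$, the last letter of $E_j$ caps two strands of the other box, so the term is contractible. If $j>m$, the first $m$ letters each merge two distinct circles. There are then at most $|D'|-m+(j-m)$ circles, and Lemma~\ref{Lem:Naive} gives the bound.

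In the second case we close up the last strand of $P_{n+1}$. The terms $E_j$ with $j\geq2$ become contractible. The term $E_0$ becomes $P_n\otimes A$, and $vE_1$ becomes $vP_n$, which the saddle maps isomorphically onto the summand $P_n\otimes\delta$. The other summand $P_n\otimes1$ is the image of our map. The remaining terms are $v^sP_n$ with $s\geq2n+1$.
\end{proof}

We also need projectors on the boundary of a 3-manifold. If $\gamma\subset\bdy N$ passes through a box $Y$, we insert $P_n$ by forming $X\otimes_{\cC(Y)}\Hom(-,P_n)$. Here $X$ is the module of $N$, and $\cC(Y)$ acts on the second factor by evaluation. By (B1), the result is filtered by the complexes of $N$ with the terms of $P_n$ inserted. For a ball we recover $\br D$. Proposition~\ref{Prop:Glue} is natural in the boundary conditions, so it remains valid when there are boxes away from the cutting surface.

\section{The filtration given by a triangulation}\label{Sec:Filtration}

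\subsection{Handles and colourings}
Let $\TT$ be an ideal triangulation of $M$ with edge set $E$, and let $\Sigma$ be its dual spine. Put $c$ in general position, so that its projection to $\Sigma$ misses the vertices, crosses the edges transversely, and has only double points. Subdivide $\Sigma$ along this projection. The vertices of $\Sigma$ are \emph{old}. A \emph{new} vertex has \emph{type one} if it lies on an edge of $\Sigma$, and \emph{type two} if it is a double point.

Thicken the cells to handles. The 0- and 1-handles form a handlebody $H$, and the 2-handle of a 2-cell $e$ is attached along an annulus $Y_e$. When $c$ is empty, $\bdy H$ is the Heegaard surface used in~\cite{MP}. Each handle meets $\bdy M$ in discs, which we call \emph{patches}. The multicurve $c$ misses the 2-handles and crosses each patch at most once.

A \emph{colouring} $w$ gives an integer $w_e$ to each 2-cell. If $w\geq0$, let $\mu^w\subset\bdy H$ consist of $w_e$ core circles in each $Y_e$. The cross-section of a 1-handle has three \emph{sides}. These are either three arcs in the annuli, or two such arcs and a point of $c$, which we count as a side of colour one. Call $w$ \emph{admissible} if the three colours are admissible at every 1-handle. In particular, the colour then jumps by $\pm1$ across the projection of $c$.

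For admissible $w$, each handle $\eta$ has a network $D_\eta(w)$. It is tetrahedral for a 0-handle, a theta graph for a 1-handle, and $w_e$ parallel circles for a 2-handle. Define
\[
\TV(w)=\prod_\eta\bigl(\chi_v\br{D_\eta(w)}\bigr)^{(-1)^{\dim\eta}},\qquad
\nu(w)=-\sum_\eta(-1)^{\dim\eta}|D_\eta(w)|,
\]
where $\dim\eta$ is the dimension of the cell. Thus $\TV(w)$ is the Turaev--Viro weight. We put $\TV(w)=0$ when $w$ is not admissible.

Let $\bt_i$ be the colouring that gives each 2-cell the number of its two sides facing $T_i$. The handles extend through the collars of $M_B$. Gluing on $F_\epsilon$ turns $\mu^w$ into $\mu^{w+\bt_i}$.

\subsection{Adding one object}
Consider any decomposition $N=N_1\cup_YN_2$, a set $\cD$ of objects, and an object $x\notin\cD$. Define
\begin{gather*}
\bar X=\Cone\bigl(X\otimes_\cD\cC(-,x)\to X(x)\bigr),\qquad
\bar Z=\Cone\bigl(\cC(x,-)\otimes_\cD Z\to Z(x)\bigr),\\
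\bar E=\Cone\bigl(\cC(x,-)\otimes_\cD\cC(-,x)\to\cC(x,x)\bigr).
\end{gather*}
Concatenation of words makes $\bar E$ an algebra, unital in homology, with modules $\bar X$ and $\bar Z$. This is Drinfeld's quotient~\cite{Dr}. Cutting a word at each occurrence of $x$ gives an isomorphism of complexes
\begin{equation}\label{Eqn:Quotient}
(X\otimes_{\cD\cup x}Z)/(X\otimes_\cD Z)\cong\bar X\otimes_{\bar E}\bar Z.
\end{equation}

\begin{lemma}\label{Lem:Reduce}
Suppose $x$ passes through boxes, with the following properties.
\begin{enumerate}
\item Filling the boxes with words in the $e_i$, not all empty, gives an object of $\cD$.
\item For $y\in\cD$, the complex $\Delta(y)$ of $Y\times[0,\ell]$, with $y$ at one end and $x$ with projectors at the other, is acyclic.
\end{enumerate}
Then $\bar X$, $\bar Z$ and $\bar E$ are quasi-isomorphic to $X(x)$, $Z(x)$ and $\cC(x,x)$ with projectors inserted in $x$.
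\end{lemma}

\begin{proof}
For a module $\Delta'$ put $R(\Delta')=\Cone(X\otimes_\cD\Delta'\to X\otimes_\cC\Delta')$. By (B1), $R(\cC(-,x))\simeq\bar X$, and $R(\cC(-,y))$ is acyclic for $y\in\cD$. The cone of $\cC(-,x)\to\Delta$ is filtered by such modules $\cC(-,y)$, by the first property. Hence $\bar X\simeq R(\Delta)$. By the second property, $R(\Delta)\simeq X\otimes_\cC\Delta$. Proposition~\ref{Prop:Glue} identifies this with $X(x)$ with projectors inserted. The same argument applies to $\bar Z$ and $\bar E$.
\end{proof}

Each map in this proof is induced by an inclusion, by gluing, or by $1\to P_n$. All of them therefore commute with gluing on a surface $F_\epsilon$, provided that this carries $\cD$ into the new $\cD$ and that the projectors are enlarged to contain the new strands.

\begin{lemma}\label{Lem:Bar}
Suppose $\bar X$, $\bar E$, $\bar Z$ have finite type and orders at least $\alpha$, $0$, $\beta$. Suppose also that the homology of $\bar E$ in degree $0$ is one dimensional.
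\begin{enumerate}
\item The complex $\bar X\otimes_{\bar E}\bar Z$ has finite type, order at least $\alpha+\beta$, and graded Euler characteristic $\chi_v(\bar X)\chi_v(\bar Z)/\chi_v(\bar E)$. Its homology in degree $\alpha+\beta$ is the tensor product of those of $\bar X$ and $\bar Z$ in degrees $\alpha$ and $\beta$.
\item A map between two such triples, whose components have orders at least $\alpha+m$, $m$, $\beta+m$, induces a map of order at least $\alpha+\beta+m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter by word length. The second statement holds on each graded piece. The second page of the spectral sequence is Tor over the connected graded algebra $H_*(\bar E)$. Computing it with the normalised bar complex gives the first statement.
\end{proof}

\subsection{The graded pieces}
Cut $M$ along $Y=\bigsqcup Y_e$, with $X$ the module of $H$ and $Z$ that of the 2-handles. The \emph{weight} of an object counts its essential circles in each $Y_e$. Fix $w\geq0$ and a set of weights that contains every $w'<w$ and no $w'\geq w$, in the product order. Let $\cD$ be the set of objects with these weights. Let $G(w)$ be the quotient by $X\otimes_\cD Z$ of the bar complex in which objects of weight $w$ are allowed too. If $w\not\geq0$, put $G(w)=0$.

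\begin{prop}\label{Prop:Pieces}
The complex $G(w)$ is acyclic unless $w$ is admissible. In the admissible case it has finite type, $\chi_vG(w)=\TV(w)$, and
\[
\ord G(w)\ \geq\sum_{\dim\eta\neq1}\ord\br{D_\eta(w)}+\sum_{\dim\eta=1}|D_\eta(w)|\ \geq\ \nu(w).
\]
Suppose that gluing on $F_\epsilon$ changes each $D_\eta(w)$ into $D_\eta(w+\bt_i)$ by creating circles and enlarging boxes, through a map of order at least $m-|D_\eta(w+\bt_i)|$. Then $\tau_{i,\epsilon}\colon G(w)\to G(w+\bt_i)$ has order at least $m+\nu(w+\bt_i)$.
\end{prop}

\begin{proof}
Put a box on $\mu^w$ wherever it crosses a 0-handle. We first study the complex of $H$ with boundary $c\cup\mu^w$ and projectors in these boxes. Cut along both ends of every 1-handle. Let $\cD_1$ be the set of objects having an arc with both ends on one side of a cross-section. By (P2), the module of the 0-handles is acyclic on $\cD_1$. If $w$ is not admissible there are no other objects, and the complex is acyclic.

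If $w$ is admissible, every other object is a sum of shifts of one matching $x$. Put a box on $x$ next to each side. The hypotheses of Lemma~\ref{Lem:Reduce} hold, by (P2). The resulting $\bar X$ is the tensor product of the tetrahedral networks. For each 1-handle $\eta$, whose matching has $s=|D_\eta|$ arcs, $\bar Z$ has a factor $v^{2s}\br{D_\eta}$ and $\bar E$ has two factors $v^s\br{D_\eta}$. By Lemma~\ref{Lem:Naive} we may apply Lemma~\ref{Lem:Bar} to \eqref{Eqn:Quotient}. This gives the contributions of the 0- and 1-handles to both formulas.

The same argument applies to the solid torus $Y_e\times[0,1]$, cut along the same cross-sections, with $n'$ core circles at one end and $n\geq n'$ boxed circles at the other. If $n'<n$, every matching has an arc returning to the boxed side, so the complex is acyclic. If $n'=n$, each network consists of $n$ parallel circles, and there are as many 0-handles as 1-handles. The complex then has finite type, order $0$ and graded Euler characteristic $1$, and its homology in degree $0$ is one dimensional.

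It follows that $\cD$ and $x=\mu^w$ satisfy the hypotheses of Lemma~\ref{Lem:Reduce}. By (B2), $G(w)$ is quasi-isomorphic to \eqref{Eqn:Quotient}. Here $\bar X$ is the complex of the first two paragraphs, $\bar E$ is a tensor product of those of the third, and $\bar Z$ is the tensor product of the networks of the 2-handles. Lemma~\ref{Lem:Bar}(1) gives the formulas.

Each step commutes with gluing on $F_\epsilon$, which we take to be a product along the 1-handles. Applying Lemma~\ref{Lem:Bar}(2) at each step gives the last statement.
\end{proof}

A surface with boundary $c$ is determined in $H_2(M;\ZZ/2)$, relative to any other, by its intersection numbers with the cocores of the 2-handles. So the homology of $G(w)$ lies in a single class $\xi$, determined by $w$ modulo $2$.

\section{Finiteness}\label{Sec:Finite}

From now on $\TT$ is 1-efficient. A \emph{family} is a set of colourings $w=w_0+\sum j_i\bt_i$, with $w_0$ fixed and $j_i\in\ZZ$. On the admissible members of a family each $j_i$ is bounded below, by the triangle inequalities. All members have the same class $\xi$ and the same jumps across $c$.

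\begin{lemma}\label{Lem:Families}
For each $d$, only finitely many families contain a colouring with $\ord G(w)\leq d$.
\end{lemma}

\begin{proof}
For a colouring $w$, let $s_f$ be half the sum of the three colours at a 1-cell $f$, and put
\[
\psi(w)=-\sum_ew_e+\sum_fs_f-\sum_{\text{vertices}}\frac{\sigma_1+\sigma_2}2.
\]
By \eqref{Eqn:Circles}, $\nu(w)\geq\psi(w)$. Let $\varphi$ be the function on $\RR^E$ given by the same formula for the unsubdivided spine. Let $a_\Delta=(\sigma_3-\sigma_2)/2$ be the corresponding function for a tetrahedron $\Delta$ of $\TT$. These functions are continuous, positively homogeneous, and piecewise linear over $\QQ$. Since $\chi(T_i)=0$, they descend to the quotient $V$ of $\RR^E$ by the span of the $\bt_i$.

Consider a nonzero rational point of $V$ at which every $a_\Delta$ vanishes. After scaling and adding vertex links, it is the weight of an embedded normal surface with at least one quadrilateral, and $\varphi=-\chi$ there. By 1-efficiency, $\varphi>0$. The set where all $a_\Delta$ vanish is a finite union of rational cones on which $\varphi$ is linear, so $\varphi>0$ at all its nonzero points. By compactness of the unit sphere, there are $C,\kappa>0$ with
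\[
\varphi+C\sum a_\Delta\geq\kappa\|\cdot\|\quad\text{on }V.
\]

Now let $w$ be admissible. Choose one cell of the subdivision in each 2-cell of $\Sigma$, and let $u\in\ZZ^E$ record their colours. Colours within one 2-cell of $\Sigma$ differ by a bounded amount. Up to bounded error, the cells inside an open cell of $\Sigma$ therefore contribute equal amounts to $\psi(w)$, with signs alternating by dimension. Hence $\psi(w)=\varphi(u)+O(1)$. Apply Lemma~\ref{Lem:Quadratic} at the old vertices in Proposition~\ref{Prop:Pieces}. We obtain
\[
\ord G(w)\geq\varphi(u)+\sum_\Delta\max\{a_\Delta(u)-O(1),0\}^2-O(1)\geq\kappa\|u\|-O(1).
\]
Finally, $w$ is determined by $u$ and finitely many choices of jumps.
\end{proof}

In particular $\psi$, and hence $\nu$, is bounded below on each family. Call a family \emph{consistent along $c_i$} if the jump in colour is constant along each component of $c_i$. It then determines a co-orientation $\epsilon$ of $c_i$, pointing towards the larger colour.

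\begin{lemma}\label{Lem:Stable}
Fix a family. If it is not consistent along $c_i$, then $\ord G(w)\geq j_i-O(1)$. In every case, $\tau_i\colon G(w)\to G(w+\bt_i)$ has order at least $j_i-O(1)$. The constants depend only on the family.
\end{lemma}

\begin{proof}
We may assume $j_i$ is large, so that $w$ and $w+\bt_i$ are both admissible or both not. We may then assume they are admissible.

Suppose the jump changes sign at a new vertex. The network there has $a=1$ and $b\geq j_i-O(1)$: the $b$ circles parallel to the patch have joined into one spiral. By \eqref{Eqn:Circles}, $\nu(w)\geq\psi(w)+b$. This proves both statements in the inconsistent case.

Otherwise let $\epsilon$ be the co-orientation of the family. Consider a patch $Q\subset T_i$ of a handle $\eta$. The network $D_\eta(w)$ contains at least $j_i-O(1)$ distinct circles running parallel to $\bdy Q$.

If $c$ misses $Q$, then $F_\epsilon$ meets the collar over $Q$ in one disc. Its effect is to create a circle around $Q$, which is then absorbed into the adjacent boxes. Absorb it into one box by Lemma~\ref{Lem:Absorb}(2), and then into the others in turn by Lemma~\ref{Lem:Absorb}(1).

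If $c$ crosses $Q$, then $F_\epsilon$ meets the collar over $Q$ in two discs. The first pushes the strand of $c$ across the half of $Q$ with the smaller colours. That strand already passes through the boxes on the other half, so Lemma~\ref{Lem:Absorb}(1) absorbs it into the remaining boxes in turn. The second disc creates a circle around the half with the larger colours, which is absorbed as before.

Doing this at each patch in $T_i$ gives $D_\eta(w+\bt_i)$. Proposition~\ref{Prop:Pieces} shows that $\tau_{i,\epsilon}$ has order at least $2j_i-O(1)$. In each degree the homologies are finite dimensional, and the maps $\tau_{i,\epsilon'}$ are all defined over $\QQ$. Where one of these maps is invertible, so is the generic combination $\tau_i$.
\end{proof}

Thus, modulo any power of $v$, the weight $\TV(w)$ is independent of $j_i$ once $j_i$ is large. Let $\TV_\infty$ be its limit over a family as all $j_i\to\infty$. This is zero unless the family is consistent along all of $c$.

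\begin{prop}\label{Prop:Finite}
The complex $K^\xi(M,c)$ has finite type. Its graded Euler characteristic is the sum of $\TV_\infty$ over the families of class $\xi$.
\end{prop}

\begin{proof}
Write $\bt_B=\sum_{i\in B}\bt_i$. List the colourings $w\geq-\sum_i\bt_i$ in order of increasing total. Replace each $C(M_B,c)$ by its bar complex, using Proposition~\ref{Prop:Glue}. At the $k$th stage allow the objects of weight $w+\bt_B$, where $w$ is among the first $k$ colourings. This is an exhaustive filtration of the cube. Its graded pieces are the cubes $B\mapsto G(w+\bt_B)$, which have finite type.

Fix $d$, and suppose the total complex of such a cube has homology in degree at most $d$. By Lemma~\ref{Lem:Families}, $w$ lies in one of finitely many families, and the $j_i$ are bounded below. They are also bounded above. Indeed, if $j_i$ is large, Lemma~\ref{Lem:Stable} makes every map $\tau_i$ of the cube a quasi-isomorphism in these degrees. So finitely many graded pieces contribute, and $K^\xi(M,c)$ has finite type. Its graded Euler characteristic is
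\[
\sum_w\sum_B(-1)^{r-|B|}\TV(w+\bt_B).
\]
Within each family this sum telescopes to $\TV_\infty$.
\end{proof}

\section{Evaluating the Euler characteristic}\label{Sec:Euler}

\subsection{The 3D index}
Let $(q)_n=\prod_{k=1}^n(1-q^k)$, with $1/(q)_n=0$ for $n<0$. By~\cite{GV}, the symmetric tetrahedral index of~\cite{GHRS} is
\begin{equation}\label{Eqn:J}
J(x,y,z)=(q)_\infty\sum_{n\in\ZZ}(-1)^n\frac{q^{n(3n+1)/2+n(x+y+z)+(xy+yz+zx)/2}}{(q)_{n+x}(q)_{n+y}(q)_{n+z}}.
\end{equation}
It satisfies $J(x+s,y+s,z+s)=v^{-s}J(x,y,z)$. We use this rule to extend it to triples of half-integers with integer differences.

Let $\vec c$ be in normal position in the boundary triangulation. Its incidence vector $h(\vec c\,)$ has three entries for each tetrahedron. These count the corners that $\vec c$ cuts off at the three pairs of opposite edges, with sign $+$ for corners on its left. Let $h(C_e)$ be the same vector for a small anticlockwise loop about one end of the edge $e$. These are the rows of the incidence matrix, as in~\cite{MP}.

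Let $\Lambda^\xi\subset\ZZ^E$ be the set of vectors congruent modulo $2$ to the edge weights of some surface with boundary $c$ and class $\xi$. The 3D index is
\begin{equation}\label{Eqn:Index}
I^\xi_\TT(\vec c\,)=\sum_{u\in\Lambda^\xi/\sum\ZZ\bt_i}v^{-\sum u_e}\prod_\Delta J\Bigl(-\tfrac12\bigl(\textstyle\sum_eu_eh(C_e)+h(\vec c\,)\bigr)_\Delta\Bigr).
\end{equation}
This is the index of~\cite{GHHR} with class $\xi$ and boundary $-[\vec c\,]$, written in terms of edge weights. It depends on $\vec c$ only through its homology class. For $\xi=0$ and $\vec c=-2\gamma$, the substitution $u=-2k$ gives the original index $I_\TT(\gamma)$ of~\cite{DGG,GHRS}.

\subsection{The stable weights}
The next computation extends that of~\cite{FKB,GV} to allow boundary curves. For a 2-cell $e$ of the subdivision, let $n_e$ be the number of its corners at new vertices.

\begin{lemma}\label{Lem:Limit}
For a family consistent along $c$, and any admissible member $w$,
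\[
\TV_\infty=v^{-\sum w_e(1-n_e/4)}\prod_{\text{old vertices}}J(-\sigma_1/2,-\sigma_2/2,-\sigma_3/2).
\]
\end{lemma}

\begin{proof}
We use the evaluations of spin networks in~\cite[Chapter~9]{KL}. A \emph{corner number} at a vertex of a network is the number of strands joining two of its edges. With $w$ running over edge colours and $x$ over corner numbers, a circle of colour $n$ and a theta graph with $s$ circles have values
\[
v^{-n}\frac{1-q^{n+1}}{1-q}\qquad\text{and}\qquad v^{-s}\frac{(q)_{s+1}\prod(q)_x}{(1-q)\prod(q)_w},
\]
where the second formula uses the three corners at one vertex. A tetrahedron, with its twelve corners, has value
\[
\frac{v^{-(p+a+b)}\prod(q)_x}{(1-q)\prod(q)_w}\sum_n(-1)^n\frac{q^{n(3n+1)/2+n(a+b)+ab/2}\,(q)_{p+a+b-n+1}}{(q)_n(q)_{n+a}(q)_{n+b}\prod_i(q)_{p_i-n}}.
\]
Let all $j_i\to\infty$. After removing the displayed powers of $v$, the three values tend to
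\[
\frac1{1-q},\qquad\frac{(q)_\infty}{1-q},\qquad\frac{(q)_\infty^2J(a,b,0)}{1-q},
\]
the last by \eqref{Eqn:J}.

These limits apply to the handles that miss $c$. In the others, consistency lets a larger projector absorb a smaller one. A 1-handle meeting $c$ then evaluates as a circle, a vertex of type one as a theta graph, and a vertex of type two as a circle.

The total power of $1-q$ is $-\chi(\Sigma)=0$. If there are $n$ tetrahedra and $n'$ vertices of type one, the vertices contribute $(q)_\infty^{2n+n'}$. This cancels against the $2n+n'$ 1-handles that miss $c$.

It remains to collect the powers of $v$. A 2-cell gives $v^{-w_e}$. Share the factor $v^{s_f}$ of each 1-handle equally between its ends. Each vertex then receives $v$ to the power
\[
\tfrac12(\sigma_1+\sigma_2+\sigma_3)-\tfrac12(\sigma_1+\sigma_2)=\tfrac12\sigma_3.
\]
At an old vertex, $v^{\sigma_3/2}J(a,b,0)=J(-\sigma_2/2,-\sigma_1/2,-\sigma_3/2)$. At a new vertex $\sigma_2=\sigma_3$, and $\sigma_3/2$ is a quarter of the sum of the colours at the four corners adjacent to the projection of $c$. These are the corners counted by $n_e$; at a vertex of type one, the cell on the far side has no corner.
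\end{proof}

By the Gauss--Bonnet formula with right angles at these corners, the numbers $1-n_e/4$ sum to $1$ over a whole 2-cell of $\Sigma$. They sum to $\frac12$ over either side of an arc of $c$ in that 2-cell. It follows that \emph{the formula of Lemma~\ref{Lem:Limit} is unchanged by a finger move of $c$ that avoids the old vertices}. Indeed, when a finger crosses an edge of $\Sigma$, it changes $\sum w_e(1-n_e/4)$ by $\pm\frac12$ in one 2-cell and by $\mp\frac12$ in the next. It changes no colour at an old vertex.

\begin{theorem}\label{Thm:Main}
Let $\TT$ be a 1-efficient ideal triangulation of $M$. Then $K^\xi(M,c)$ has finite type, and
\[
\chi_vK^\xi(M,c)=\sum_{\vec c}I^\xi_\TT(\vec c\,),
\]
where $\vec c$ runs over the orientations of $c$.
\end{theorem}

\begin{proof}
The graph on $\bdy M$ lying over the 1-skeleton of $\Sigma$ is dual to the boundary triangulation. Put $c$ in normal position. Arrange that each vertex of the dual graph lies in the central region left by the normal arcs in its triangle, and that $c$ meets the graph minimally subject to this.

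Given a consistent family, orient $c$ so that the larger colour is on its right. Let $u\in\ZZ^E$ record the colours of the cells pierced by the edges of $\TT$. The orientation and $u$ determine $w$. The parity conditions hold, with class $\xi$, exactly when $u\in\Lambda^\xi$, and the triangle inequalities hold once all $j_i$ are large. So the consistent families of class $\xi$ correspond to pairs of an orientation $\vec c$ and a term of \eqref{Eqn:Index}.

The colour of a 2-cell next to an old vertex differs from $u_e$ by the signed number of normal arcs cutting off the corresponding corners of boundary triangles. Hence the three sums $\sigma$ at the vertex dual to $\Delta$ are the entries of $(\sum u_eh(C_e)+h(\vec c\,))_\Delta$.

Next, the sum $\sum w_e(1-n_e/4)$ equals $\sum u_e$ plus $\pm\frac12$ for each arc of $c$ in a 2-cell of $\Sigma$. The sign is positive when the edge of $\TT$ lies on the left of the arc. The curve crosses the dual graph exactly when it changes between turning left and turning right. So the signs alternate along each component, and cancel.

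By Lemma~\ref{Lem:Limit}, $\TV_\infty$ is the corresponding term of \eqref{Eqn:Index}. The theorem now follows from Proposition~\ref{Prop:Finite}.
\end{proof}

\section{Reversing a peripheral class}\label{Sec:Weyl}

Dragging the ends of the edges around a cusp, across $c$, does not change the topology. However, it raises the weights of surfaces spinning one way and lowers the weights of those spinning the other way. We show that the two effects must balance.

\begin{theorem}\label{Thm:Weyl}
Let $\TT$ be 1-efficient. Then $I^\xi_\TT(\vec c\,)$ is unchanged when the orientation of $\vec c$ is reversed on any one boundary torus.
\end{theorem}

\begin{proof}
Let $c_i$ consist of $n_i$ normally parallel curves. Fix a transverse direction on each $T_i$ with $n_i>0$, so that a co-orientation $\epsilon$ gives each curve a sign. Let $k_i$ be the sum of the signs on $T_i$. By \eqref{Eqn:Index}, the index depends only on $k=(k_1,\dots,k_r)$; call it $I(k)$. It is the same whether it is computed with $n_i$ curves or with $|k_i|$.

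Let $V_i$ be the number of ends of edges of $\TT$ on $T_i$. For each such end, when $n_i>0$, push a finger from the curve immediately behind it to just short of it. Choose the fingers disjoint and avoiding the old vertices. If both ends of an edge receive fingers, let the two tips cross in projection next to the edge. The edge can then be slid across either tip or both, and remains the cocore of a 2-handle.

For a set $B$ of tori with $n_i>0$, let $E_B$ be the system of arcs obtained by sliding the edges across the tips on these tori. Pushing each curve of $c_i$ across all the ends in the annulus ahead of it gives a multicurve isotopic to $c_i$ in the complement of the ends. Therefore $(M,c,E_B)$ is carried to $(M,c,E_\emptyset)$ by a diffeomorphism isotopic to the identity. Let $\ell_B(w)$ be the total colour of the cells pierced by $E_B$, and put
\[
Z_B(z)=\sum_{w\text{ of class }\xi}\TV(w)\,z^{\ell_B(w)}.
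\]

We claim that $Z_B$ does not depend on $B$. Fix the colours $u$ of the cells pierced by $E_B$; finitely many admissible $w$ extend them. Consider the complex of the exterior of $E_B$, with boundary $c$ and $u_e$ boxed meridians about each arc. By Lemma~\ref{Lem:Reduce}, it depends only on $(M,c,E_B,u)$ up to quasi-isomorphism. Filter it as in Proposition~\ref{Prop:Pieces}, with the 2-handles about $E_B$ left out. Its graded Euler characteristic, multiplied by the values of circles of colours $u_e$, is the sum of $\TV(w)$ over the extensions of $u$. This proves the claim.

Fix a nonempty set $L$ of tori with $n_i>0$. Then
\begin{equation}\label{Eqn:Flux}
\sum_w\TV(w)\sum_{B\subset L}(-1)^{|B|}z^{\ell_B(w)}=0.
\end{equation}
Work modulo $v^d$. Finitely many families contribute. In each, divide the range of every $j_i$ into finitely many small values and a tail on which $\TV(w)$ is independent of $j_i$. This writes \eqref{Eqn:Flux} as a finite sum of rational functions. A term whose tails are indexed by a set $R$ has denominator $\prod_{i\in R}(1-z^{V_i})$, and by Lemma~\ref{Lem:Stable} we may assume it is consistent along $c_i$ for $i\in R$.

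For $i\in L\cap R$, adding $i$ to $B$ changes $\ell_B(w)$ by a constant $d_i$, namely the sum of the signs of the $V_i$ fingers crossed. So the alternating sum in \eqref{Eqn:Flux} is divisible by $\prod_{i\in L\cap R}(1-z^{d_i})$. If $L\not\subset R$, it has a further factor $1-z$. It follows that each term vanishes at $z=1$ to order at least $|L|-r$, and to greater order unless $R$ contains every torus.

The fingers do not change $\TV_\infty$, by the observation after Lemma~\ref{Lem:Limit}. So the coefficient of $(1-z)^{|L|-r}$ in \eqref{Eqn:Flux} gives
\[
\sum_\epsilon I(k(\epsilon))\prod_{i\in L}d_i(\epsilon)=0.
\]
Average over the permutations of the curves on each torus. This replaces $d_i$ by $V_ik_i/n_i$, so
\[
\sum_\epsilon I(k(\epsilon))\prod_{i\in L}k_i(\epsilon)=0.
\]

Now induct on $\sum n_i$. The terms with some $|k_i|<n_i$ cancel, by the inductive hypothesis. What remains is
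\[
\sum_{\eta_i=\pm1}I(\eta_1n_1,\dots,\eta_rn_r)\prod_{i\in L}\eta_i=0.
\]
As this holds for every nonempty $L$, the function $\eta\mapsto I(\eta_1n_1,\dots,\eta_rn_r)$ is constant.
\end{proof}

\section{Essential surfaces and examples}\label{Sec:Examples}

Call a closed embedded surface \emph{essential} if each component is two-sided and $\pi_1$-injective, and is neither a sphere nor boundary parallel. The surface may be disconnected or empty. The following argument adapts the one Asaeda and Frohman used for the Bar-Natan skein module~\cite{AF}.

\begin{theorem}\label{Thm:Essential}
Let $M$ be irreducible with incompressible boundary. The isotopy classes of closed essential surfaces with Euler characteristic $-d$ are linearly independent in $\bigoplus_\xi\HH^\xi_{0,d}(M,\emptyset)$.
\end{theorem}

\begin{proof}
We define a map $\Phi$ to the vector space spanned by these isotopy classes. Given a configuration with a label $1$ or $\delta$ on each circle, fill the blobs with discs, and put a dot on those labelled $\delta$. Give each component of the resulting surface a value:
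\begin{enumerate}
\item $1$ for an undotted essential component, and for a sphere with one dot;
\item $2$ for an undotted torus that is not $\pi_1$-injective;
\item $0$ otherwise.
\end{enumerate}
Let $\Phi$ be the product of the values, times the isotopy class of the union of the essential components.

We check that $\Phi$ is unchanged when blobs are enlarged. By~\cite{BN}, it suffices to check the sphere relations, which are clear, and the neck-cutting relation. This equates a surface with the sum of its compressions along a disc, dotted on one side or on the other. If the boundary of the disc is inessential in the surface, the compression splits off a sphere. Since $M$ is irreducible, the type of the component and the isotopy class of the essential part are unchanged, and the relation holds. If the boundary is essential and the component is an undotted torus, both sides have the factor $2$. In all other cases both sides vanish, since each compressed surface has a twice dotted sphere or a dotted component that is not a sphere.

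So $\Phi$ is defined on $H_0C(M,\emptyset)$. It vanishes on the image of each $\tau_i$, because boundary parallel tori have value $0$. It therefore descends to $\bigoplus_\xi\HH^\xi_{0,d}(M,\emptyset)$, where it sends each essential surface to its own isotopy class.
\end{proof}

In particular, if $M$ contains an essential torus, its parallel copies make the homology infinite dimensional in degree zero. So some hypothesis such as 1-efficiency is needed in Theorem~\ref{Thm:Main}.

\begin{example}
Let $M$ be a solid torus. Cutting along a meridian disc gives $C(M,\emptyset)\simeq\Bbbk$, generated by the empty surface. A boundary parallel torus compresses, so $\tau_1$ is a nonzero multiple of the identity and the homology vanishes. By Theorem~\ref{Thm:Main}, every 1-efficient triangulation of the solid torus has $I^0_\TT(0)=0$. Among irreducible manifolds with torus boundary, only the solid torus has vanishing homology for $c=\emptyset$, since otherwise the empty surface is nonzero by Theorem~\ref{Thm:Essential}.
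\end{example}

\begin{example}
For the two-tetrahedron triangulation of the figure-8 knot complement, the index is~\cite{GHHR}
\[
I^0_\TT(0)=\sum_{k\in\ZZ}q^kJ(2k,k,0)^2=1-2q-3q^2+2q^3+8q^4+18q^5+\cdots.
\]
By Theorem~\ref{Thm:Main}, the groups $\HH^0_{h,2}(M,\emptyset)$ with $h$ odd have total dimension at least $2$, and the groups $\HH^0_{h,4}(M,\emptyset)$ with $h$ odd have total dimension at least $3$. Individual surfaces only give classes with $h=0$. So these coefficients of the index are detecting families of surfaces, and the higher homology cannot be dispensed with.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{AF} M.~Asaeda and C.~Frohman, \emph{A note on the Bar-Natan skein module}, Internat. J. Math. \textbf{18} (2007), 1225--1243.

\bibitem{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. \textbf{9} (2005), 1443--1499.

\bibitem{CHR} D.~Celoria, C.~D. Hodgson, and J.~H. Rubinstein, \emph{The 3D index and Dehn filling}, preprint, 2025.

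\bibitem{CK} B.~Cooper and V.~Krushkal, \emph{Categorification of the Jones--Wenzl projectors}, Quantum Topol. \textbf{3} (2012), 139--180.

\bibitem{DGG} T.~Dimofte, D.~Gaiotto, and S.~Gukov, \emph{3-manifolds and 3d indices}, Adv. Theor. Math. Phys. \textbf{17} (2013), 975--1076.

\bibitem{Dr} V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem{DGR} N.~M. Dunfield, S.~Garoufalidis, and J.~H. Rubinstein, \emph{Counting essential surfaces in 3-manifolds}, Invent. Math. \textbf{228} (2022), 717--775.

\bibitem{FKB} C.~Frohman and J.~Kania-Bartoszynska, \emph{The quantum content of the normal surfaces in a three-manifold}, J. Knot Theory Ramifications \textbf{17} (2008), 1005--1033.

\bibitem{GRW} S.~Galatius and O.~Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014), 257--377.

\bibitem{GJKL} D.~Gang, K.~Jeong, T.~Kim, and S.~Lee, \emph{Refined 3D index}, arXiv:2604.17449.

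\bibitem{GHHR} S.~Garoufalidis, C.~D. Hodgson, N.~R. Hoffman, and J.~H. Rubinstein, \emph{The 3D-index and normal surfaces}, Illinois J. Math. \textbf{60} (2016), 289--352.

\bibitem{GHRS} S.~Garoufalidis, C.~D. Hodgson, J.~H. Rubinstein, and H.~Segerman, \emph{1-efficient triangulations and the index of a cusped hyperbolic 3-manifold}, Geom. Topol. \textbf{19} (2015), 2619--2689.

\bibitem{GK} S.~Garoufalidis and R.~Kashaev, \emph{A meromorphic extension of the 3D index}, Res. Math. Sci. \textbf{6} (2019); arXiv:1706.08132.

\bibitem{GV} S.~Garoufalidis and R.~van der Veen, \emph{The FKB invariant is the 3d index}, Quantum Topol. \textbf{13} (2022).

\bibitem{Hog} M.~Hogancamp, \emph{A polynomial action on colored $\mathfrak{sl}_2$ link homology}, Quantum Topol. \textbf{10} (2019); arXiv:1405.2574.

\bibitem{HRW} M.~Hogancamp, D.~E.~V. Rose, and P.~Wedrich, \emph{Bordered invariants from Khovanov homology}, arXiv:2404.06301.

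\bibitem{KL} L.~H. Kauffman and S.~L. Lins, \emph{Temperley--Lieb recoupling theory and invariants of 3-manifolds}, Ann. of Math. Stud. 134, Princeton University Press, 1994.

\bibitem{Kh} M.~Khovanov, \emph{A categorification of the Jones polynomial}, Duke Math. J. \textbf{101} (2000), 359--426.

\bibitem{MP} D.~V. Mathews and J.~S. Purcell, \emph{A symplectic basis for 3-manifold triangulations}, arXiv:2208.06969.

\bibitem{MW} S.~Morrison and K.~Walker, \emph{Blob homology}, Geom. Topol. \textbf{16} (2012), 1481--1607.

\bibitem{NZ} W.~D. Neumann and D.~Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology \textbf{24} (1985), 307--332.

\bibitem{Roz} L.~Rozansky, \emph{Khovanov homology of a unicolored B-adequate link has a tail}, Quantum Topol. \textbf{5} (2014), 541--579.

\bibitem{Seg} G.~Segal, \emph{Classifying spaces and spectral sequences}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{34} (1968), 105--112.

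\end{thebibliography}

\end{document}
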